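\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,latexsym}
\usepackage[T1]{fontenc}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\Box$\bigbreak}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\medskip\par\noindent}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\mac}{\mathcal}

\title{Products of trees, and the Euclidean distortion\\ of minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every series-parallel graph $H$, the shortest-path metrics of edge-weighted graphs with no $H$ minor embed with bounded distortion in a product of boundedly many trees. This is false for every $H$ that is not series-parallel. As a consequence we determine the Euclidean distortion of every proper minor-closed class of graphs. For its $n$-vertex members, the worst-case distortion is $\Theta(1)$ if the class omits a forest; $\Theta(\sqrt{\log\log n})$ if it contains all forests but omits a series-parallel graph; and $\Theta(\sqrt{\log n})$ otherwise. What is new is the upper bound in the middle case.
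\end{abstract}

\section{Introduction}

Graphs are finite and simple unless we say otherwise, and a graph is {\em series-parallel} if it has no $K_4$ minor. A graph is {\em weighted} if each edge has a positive length, and then $d_G$ denotes the shortest-path metric on $V(G)$. A map between metric spaces has {\em distortion} at most $D$ if, after rescaling, it multiplies every distance by a factor between $1$ and $D$.

For a class $\mac C$ of graphs, let $c_2(\mac C,n)$ be the least $D$ such that every connected member of $\mac C$ with at most $n$ vertices, however it is weighted, embeds in Hilbert space with distortion at most $D$. For the class of all graphs this is $\Theta(\log n)$, by theorems of Bourgain~\cite{bourgain85} and Linial, London and Rabinovich~\cite{LLR}. What happens for the other minor-closed classes? The general bound is due to Rao~\cite{rao} (see also~\cite{KLMN}), and Newman and Rabinovich~\cite{NR} showed that it is attained:

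\begin{thm}\label{rao}
If a minor-closed class $\mac C$ omits some graph, then $c_2(\mac C,n)=O(\sqrt{\log n})$. If $\mac C$ contains all series-parallel graphs, then $c_2(\mac C,n)=\Omega(\sqrt{\log n})$.
\end{thm}

For trees the answer is much smaller. The lower bound here is due to Bourgain~\cite{bourgain86} and the upper bound to Matou\v{s}ek~\cite{matousek}:

\begin{thm}\label{trees}
If $\mac C$ is the class of all forests, then $c_2(\mac C,n)=\Theta(\sqrt{\log\log n})$.
\end{thm}

Classes that omit a forest have bounded path-width~\cite{GM1}, and so a theorem of Abraham, Filtser, Gupta and Neiman~\cite{AFGN} gives:

\begin{thm}\label{pw}
If a minor-closed class $\mac C$ omits some forest, then $c_2(\mac C,n)=O(1)$.
\end{thm}

This leaves the classes that contain every forest and omit some series-parallel graph. Examples are the $k$-outerplanar graphs, the graphs with no $K_{2,t}$ minor, and the graphs with no $k$ disjoint cycles. For these, \ref{rao} and \ref{trees} give only $\Omega(\sqrt{\log\log n})$ and $O(\sqrt{\log n})$. Some special cases are understood; in particular, for outerplanar graphs an upper bound of $O(\sqrt{\log\log n})$ follows from the random Lipschitz maps to trees of Lee, Mendel and Moharrami~\cite{LMM}. But as far as we know, Rao's bound has not been improved in general, or even for $k$-outerplanar graphs with $k\ge2$. We will show that the answer is $\Theta(\sqrt{\log\log n})$ for all these classes.

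Several related kinds of embedding have been studied. Random embeddings in dominating trees, with bounded expected distortion, are known for outerplanar graphs~\cite{GNRS}, for $k$-outerplanar graphs~\cite{CGNRS,CCELV} and for graphs of bounded path-width~\cite{LS}. These give embeddings in $L_1$, but they do not give good embeddings in Hilbert space, because the individual maps need not have bounded Lipschitz constant. Very recently, embeddings in $L_1$ with bounded distortion have been announced for planar graphs and for graphs of bounded tree-width~\cite{openai}, and graphs of bounded tree-width have been shown to have covers by two trees with bounded stretch~\cite{LPTT}. These results apply to all series-parallel graphs, so they do not distinguish the classes we are interested in.

Our method comes from a paper of Chudnovsky, Codsi, Divoux, Seymour and Yepremyan~\cite{rough} on the structure of series-parallel graphs. They give each edge of a tree-decomposition a ``score'', which measures how many rounds of alternate series and parallel doubling can be found as a rooted minor beyond that edge. Scores are monotone and bounded. On a ``plateau'' where the score is constant, one of the two kinds of doubling is impossible, and the parity of the score says which. We will give scores to the balls of a weighted graph instead. The plateau becomes a range of scales, and the missing kind of doubling restricts the geometry at those scales.

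\section{Statement of results}

When a tree is the target of a map, we mean a finite weighted tree with its edges filled in as intervals. Let us say a finite metric space $(Y,d)$ is {\em $m$-arboreal} if there are $1$-Lipschitz maps $f_1,\ldots,f_m$ from $Y$ to trees such that
$$\max_j d(f_j(x),f_j(y))\ge d(x,y)/m\qquad\text{for all }x,y\in Y.$$
A class of graphs is {\em arboreal} if there exists $m$ such that every connected member, however it is weighted, is $m$-arboreal. Our main result is:

\begin{thm}\label{main}
For every series-parallel graph $H$, the class of graphs with no $H$ minor is arboreal.
\end{thm}

It completes the classification:

\begin{thm}\label{classify}
Let $\mac C$ be a minor-closed class that omits some graph. Then $c_2(\mac C,n)$ is
\begin{itemize}
\item $O(1)$, if $\mac C$ omits some forest;
\item $\Theta(\sqrt{\log\log n})$, if $\mac C$ contains all forests and omits some series-parallel graph;
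\item $\Theta(\sqrt{\log n})$, if $\mac C$ contains all series-parallel graphs.
\end{itemize}
\end{thm}

It also has a converse, and it determines which classes have embeddings in $\ell_1$ of logarithmic dimension:

\begin{thm}\label{equiv}
For a minor-closed class $\mac C$, the following are equivalent:
\begin{itemize}
\item $\mac C$ omits some series-parallel graph;
\item $\mac C$ is arboreal;
\item every connected weighted $n$-vertex member of $\mac C$ embeds with distortion $O(1)$ in $\ell_1^{O(\log n)}$.
\end{itemize}
\end{thm}

Sections~\ref{sec:glue} and~\ref{sec:slack} develop two ways to combine maps to trees. Sections~\ref{sec:K2t} and~\ref{sec:marked} deal with the metrics that arise when parallel doubling and series doubling, respectively, are impossible. Scores are introduced in Section~\ref{sec:scores}, and \ref{main} is proved in Section~\ref{sec:proof}. The other two theorems are deduced in Section~\ref{sec:converses}. We make no attempt to optimize $m$.

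\section{Gluing maps to trees}\label{sec:glue}

We need two known theorems. The first says that weighted graphs with an excluded minor have Assouad--Nagata dimension at most two (Liu~\cite{liu}).

\begin{thm}\label{nagata}
For every $r$ there exists $K\ge1$ with the following property. If $G$ is a connected weighted graph with no $K_r$ minor and $\Delta>0$, then $V(G)$ can be partitioned into sets of diameter at most $K\Delta$, and these sets can be coloured with three colours, such that distinct sets of the same colour are at distance more than $\Delta$.
\end{thm}

The second is the ``Steiner point removal'' theorem of Chang, Conroy, Le, Milenkovi\'c, Solomon and Than~\cite{SPR}.

\begin{thm}\label{spr}
For every $r$ there exists $a$ with the following property. If $G$ is a connected weighted graph with no $K_r$ minor and $\emptyset\ne Z\subseteq V(G)$, then there is a weighted minor $M$ of $G$ with vertex set $Z$, each $z\in Z$ belonging to its own branch set, such that $d_G\le d_M\le a\,d_G$ on $Z$.
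\end{thm}

Fix $r\ge4$, and $K$ as in \ref{nagata}. A {\em space} is a set of vertices of a connected weighted graph with no $K_r$ minor, with the metric inherited from that graph. We write $B(x,R)$ for a closed ball. Within a proof, we call a space {\em arboreal} if it is $m$-arboreal for some $m$ that does not depend on the graph or its edge-lengths. This property passes to subsets, and is preserved if the metric is changed by a bounded factor. Every space of bounded size has it, as we see by using the distances to its points.

We will often use that {\em an $L$-Lipschitz map from a subset of a space to a tree extends to an $L$-Lipschitz map from the whole space to the same tree}. To see this, add one point at a time. Its image must lie in certain balls of the tree; these are subtrees and pairwise intersect, so they have a common point.

An {\em adhesion} of a tree-decomposition is the intersection of two adjacent bags.

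\begin{thm}\label{onesum}
Let $G$ be a connected weighted graph, and $W\subseteq V(G)$. Suppose that $G$ has a tree-decomposition in which every adhesion is a subset of $W$ of size at most one, and the intersection of $W$ with each bag is $m$-arboreal. Then $W$ is $m^2$-arboreal.
\end{thm}
\Proof
Since $G$ is connected, we may discard empty bags and assume that no adhesion is empty. For each $j$, glue together the $j$th trees of adjacent bags at the images of their common vertex. Distances in $G$ and in the glued trees both add up along paths of the decomposition. So the resulting maps $f_j$ are $1$-Lipschitz, and $\sum_j d(f_j(x),f_j(y))\ge d_G(x,y)/m$. This proves \ref{onesum}.~\bbox

The next lemma is a Whitney-type covering. Coverings like this have been used to patch local embeddings together by Lang and Plaut~\cite{LP} and Seo~\cite{seo}; see also~\cite{LSch}.

\begin{thm}\label{cells}
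Let $Y$ be a space and let $\rho:Y\to[0,\infty)$ be $1$-Lipschitz, such that every ball $B(y,\rho(y))$ is $m$-arboreal. Then there is a family of subsets of $Y$, called {\em cells}, such that each cell $D$ has one of six colours, a {\em scale} $s_D>0$, and maps $\psi_{D,1},\ldots,\psi_{D,2m}$ from $Y$ to rooted trees, with the following properties.
\begin{itemize}
\item Each cell $D$ has diameter at most $9Ks_D$, and $s_D\le\rho\le42Ks_D$ on $D$. Distinct cells $D,D'$ of the same colour are at distance at least $\max(s_D,s_{D'})$.
\item Each $\psi_{D,j}$ is $6K$-Lipschitz, and sends $Y\setminus D$ to the root.
\item Every $x$ with $\rho(x)>0$ belongs to a cell $D$ such that $\psi_{D,j}(x)$ has distance $s_D$ from the root for all $j>m$, and such that for each $y\in Y$, either $d(\psi_{D,j}(x),\psi_{D,j}(y))\ge d(x,y)/m$ for some $j$, or $\psi_{D,j}(y)$ is the root for all $j>m$.
\end{itemize}
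\end{thm}
\Proof
For each integer $i$, let $s=2^i/(20K)$, and use \ref{nagata} with $\Delta=5s$ to partition the set $\{y:2^i\le\rho(y)<2^{i+1}\}$. Give each part $U$ the scale $s$, and colour it by its colour from \ref{nagata} together with the parity of $i$. Distinct parts of the same colour, with scales $s\ge s'$, are at distance at least $5s$; for if $s>s'$, then the values of $\rho$ on them differ by at least $2^{i-1}=10Ks$.

The cell corresponding to $U$ is $D=\{y:d(y,U)<2s\}$, and the first bullet follows. Let $U^+=\{y:d(y,U)\le s\}$, and choose $x_0\in U$. Since $U^+\subseteq B(x_0,\rho(x_0))$, there are maps $f_1,\ldots,f_m$ showing that $U^+$ is $m$-arboreal. Root the $j$th tree at $f_j(x_0)$, so that $f_j(U^+)$ is within distance $6Ks$ of the root. The map that equals $f_j$ on $U^+$ and sends $Y\setminus D$ to the root is $6K$-Lipschitz; let $\psi_{D,j}$ be a $6K$-Lipschitz extension of it. For $j>m$, let $\psi_{D,j}(y)=\max(0,s-d(y,U))$, with values in the interval $[0,s]$ rooted at $0$.

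The third bullet holds for $x\in U$: the first alternative applies if $y\in U^+$, and the second otherwise. This proves \ref{cells}.~\bbox

We use these maps as follows. Fix a colour and an index $j$, and let $g$ be an $\eta$-Lipschitz map from $Y$ to a tree, constant on each cell of that colour. For each such cell $D$, attach the tree of $\psi_{D,j}$ by its root at the point $g(D)$. Let $f=\psi_{D,j}$ on each such $D$, and $f=g$ elsewhere. We say $f$ is obtained by {\em grafting} onto $g$. If $x\notin D$ and $y\in D$, then $\psi_{D,j}(y)$ is within distance $6Kd(x,y)$ of the root, and so $f$ is $(12K+\eta)$-Lipschitz.

\begin{thm}\label{scale}
For all $m$ and $a\ge1$ there exists $m'$, depending only on $m,a,r$, with the following property. Let $Y,\rho$ be as in \ref{cells}, and let $Z\subseteq Y$ be $m$-arboreal, with $d(y,Z)\le a\rho(y)$ for all $y\in Y$. Then $Y$ is $m'$-arboreal.
\end{thm}
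\Proof
Take $1$-Lipschitz extensions to $Y$ of the $m$ maps for $Z$. Take also the $12m$ maps obtained by grafting onto a constant map, one for each colour and index. Let $x,y\in Y$, with $\rho(x)\ge\rho(y)$.

If $d(x,y)\ge8am\rho(x)$, then by comparing $x,y$ with their nearest points in $Z$, we see that one of the first $m$ maps separates them by at least $d(x,y)/m-4a\rho(x)\ge d(x,y)/(2m)$. Otherwise, by \ref{cells}, one of the grafted maps separates them by at least the smaller of $d(x,y)/m$ and $\rho(x)/(42K)\ge d(x,y)/(336Kam)$. After rescaling, this proves \ref{scale}.~\bbox

The second statement below is an analogue of the ``peeling lemma'' of Lee and Sidiropoulos~\cite{LSpeel}.

\begin{thm}\label{peel}
For all $m$ there exists $m'$ such that the following hold for every connected weighted graph $G$ with no $K_r$ minor.
\begin{itemize}
\item The union of two $m$-arboreal subsets of $V(G)$ is $m'$-arboreal.
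\item Let $\emptyset\ne Z\subseteq W\subseteq V(G)$. If $Z$ is $m$-arboreal, and for each component $X$ of $G\setminus Z$ the set $W\cap V(X)$ is $m$-arboreal in the metric $d_X$, then $W$ is $m'$-arboreal.
\end{itemize}
\end{thm}
\Proof
Apply \ref{scale} with $\rho(y)=d_G(y,Z)/3$, where for the first statement $Z$ is one of the two sets. If $y\notin Z$, a shortest path between two points of $B(y,\rho(y))$ stays within distance $2\rho(y)$ of $y$, and so is disjoint from $Z$. This proves \ref{peel}.~\bbox

\section{Slack components}\label{sec:slack}

Each use of \ref{peel} makes the constants worse. Here is a situation in which we can peel any number of times. It extends the ``slack structures'' that Gupta, Newman, Rabinovich and Sinclair~\cite{GNRS} introduced for outerplanar graphs.

Let $C=10^8K^3$. If $W\subseteq V(G)$, a component $X$ of $G\setminus W$ is {\em slack} if every path with ends $u,v\in W$ and with nonempty interior in $X$ has length at least $Cd_G(u,v)$. It is important that $C$ does not depend on $m$.

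\begin{thm}\label{slack}
For all $m$ there exists $m'$ with the following property. Let $G$ be a connected weighted graph with no $K_r$ minor, and let $\emptyset\ne W_0\subseteq\cdots\subseteq W_n\subseteq V(G)$, where $W_0$ is $m$-arboreal. Suppose that for $0\le i<n$, every component $X$ of $G\setminus W_i$ that meets $W_{i+1}$ is slack, and $V(X)\cap W_{i+1}$ is $m$-arboreal in the metric $d_G$. Then $W_n$ is $m'$-arboreal.
\end{thm}
\Proof
Let $L=13K$, $\eta=1/(10^4K)$ and $c=1/(400Km)$. By induction on $i$, we construct $12m$ maps $f$ from $W_i$ to trees, one for each colour and index of \ref{cells}, such that each is $L$-Lipschitz and
$$\sum_f d(f(x),f(y))\ge c\,d_G(x,y)\qquad\text{for all }x,y\in W_i.$$
For $i=0$ this is clear, so suppose that we have the maps on $W_i$. Write $\delta(y)=d_G(y,W_i)$.

Let $X$ be a component of $G\setminus W_i$ that meets $W_{i+1}$, and let $N$ be the set of its neighbours in $W_i$. Let $d^+$ be the metric of the subgraph formed by the edges with an end in $X$. Since $X$ is slack, $d^+\ge Cd_G$ on $N$. Let $Y=N\cup(V(X)\cap W_{i+1})$, with the metric $d^+$, and let $\rho=\delta/3$. The metrics $d^+$ and $d_G$ agree on each ball $B(y,\rho(y))$, so we may apply \ref{cells} to $Y$. No cell meets $N$.

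\step{1}{For each of the maps $f$, there is an $\eta$-Lipschitz map $g$ from $Y$ to the tree of $f$ that agrees with $f$ on $N$ and is constant on each cell of the colour of $f$.}
For $p\in N$ let $\pi(p)=p$. For $p$ in a cell $D$ of the given colour, let $\pi(p)$ be a vertex of $N$ nearest to $D$, the same for all $p\in D$; thus $d^+(p,\pi(p))\le 9Ks_D+126Ks_D$. Such a cell has distance at least $s_D$ from $N$ and from the other cells of its colour. Hence $\pi$ is $271K$-Lipschitz with respect to $d^+$. But $f$ is $(L/C)$-Lipschitz on $(N,d^+)$, and $271KL/C\le\eta$. So we may take $g$ to be an extension of $f\circ\pi$. This proves (1).

\medskip

Extend each $f$ to $Y$ by grafting onto the corresponding $g$. Do this for every $X$, and put $g=f$ on $W_i$. On each $(Y,d^+)$ the extended map is $(12K+\eta)$-Lipschitz, and so $L$-Lipschitz. It follows that it is $L$-Lipschitz on $(W_{i+1},d_G)$, as we see by cutting a shortest path at its first and last vertices in $W_i$, if it has any.

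\step{2}{The lower bound holds on $W_{i+1}$.}
Let $x,y\in W_{i+1}$ with $\delta(x)\ge\delta(y)$. We may assume that $x\notin W_i$; let $Y$ be the space above that contains $x$, and let $D$ be as in the third bullet of \ref{cells}. If $y\in Y$ and the first alternative of that bullet holds, we are done.

Otherwise $d(f(x),f(y))\ge d(g(x),g(y))+s_D$ for $m$ of the maps $f$, and $d(f(x),f(y))\ge d(g(x),g(y))$ for all of them. Let $u,v$ be vertices of $W_i$ nearest to $x,y$ respectively. By (1), $d(g(x),f(u))$ and $d(g(y),f(v))$ are at most $\eta\delta(x)$. Since $s_D\ge\delta(x)/(126K)$, it follows that
$$\sum_f d(f(x),f(y))\ \ge\ c\,d_G(u,v)-24m\eta\delta(x)+\frac{m\delta(x)}{126K}\ \ge\ c\,d_G(u,v)+2c\,\delta(x)\ \ge\ c\,d_G(x,y).$$
This proves (2), and hence proves \ref{slack}.~\bbox

\section{Excluding $K_{2,t}$}\label{sec:K2t}

\begin{thm}\label{K2t}
For every $t$, the class of graphs with no $K_{2,t}$ minor and no $K_r$ minor is arboreal.
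\end{thm}
\Proof
We use a simple kind of score. For distinct vertices $p,q$ of a graph $G$, let $\kappa(G,p,q)$ be the largest $k$ such that $G$ has a $K_{2,k}$ minor in which $p,q$ belong to the two branch sets of the side of size two, one to each. If $G$ is two-connected, let $\kappa(G)$ be the minimum of $\kappa(G,p,q)$ over all $p\ne q$. If $B$ is a two-connected subgraph of $G$, there are two disjoint paths from $\{p,q\}$ to $B$, and so $\kappa(B)\le\kappa(G)$.

We prove by induction on $k$ that the graphs with no $K_r$ minor in which every two-connected block $B$ satisfies $\kappa(B)<k$ form an arboreal class. The case $k=t$ implies the theorem, and for $k=1$ these graphs are forests. Assume that the statement holds for $k$. By \ref{onesum}, it suffices to show that a two-connected weighted graph $G$ with no $K_r$ minor and with $\kappa(G)\le k$ is arboreal.

First we pass to the ``greedy spanner'' of~\cite{greedy}. Examine the edges in order of increasing length, and keep an edge if its ends are not yet joined, among the edges kept, by a path of at most $C$ times its length. The resulting subgraph $G_1$ satisfies $d_G\le d_{G_1}\le Cd_G$. By considering the last edge added to a cycle, we see that for every edge $uv$ of $G_1$, every other path of $G_1$ between $u,v$ is more than $C$ times as long as $uv$. In particular $G_1$ has girth at least five.

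By splitting repeatedly along separating cliques of size at most two, we obtain a tree-decomposition of $G_1$ whose adhesions are such cliques, and whose bags induce connected subgraphs with no such separating clique. These subgraphs are isometric in $G_1$. Choose a root, and let $W_i$ be the union of the bags at depth at most $i$. Every component of $G_1\setminus W_i$ is slack, and its intersection with $W_{i+1}$ lies in one bag. So by \ref{slack}, it is enough to show that the subgraph $A$ induced on each bag is arboreal.

We may assume that $|V(A)|\ge3$, and so $A$ is two-connected. Choose $p,q$ with $\kappa(A,p,q)\le k$, and let $\Gamma$ be a shortest path of $A$ between $p,q$ among those with at least two edges.

\step{1}{Every two-connected block $B$ of $A\setminus V(\Gamma)$ satisfies $\kappa(B)<k$.}
Suppose that $\kappa(B)\ge k$, and let $X$ be the component of $A\setminus V(\Gamma)$ containing $B$. Say distinct $u,v\in V(\Gamma)$ are {\em linked} if there are disjoint paths $P_u,P_v$ from $B$ to $u,v$, with interiors in $X\setminus V(B)$. Linked vertices are consecutive on $\Gamma$. For otherwise, a $K_{2,k}$ minor of $B$ rooted at the ends of $P_u,P_v$, together with the part of $\Gamma$ strictly between $u$ and $v$, shows that $\kappa(A,p,q)>k$.

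By Menger's theorem there is a linked pair $u,v$, with paths $P_u,P_v$ say. Since the clique $\{u,v\}$ does not separate $A$, some $w\in V(\Gamma)\setminus\{u,v\}$ has a neighbour in $X$. Let $Q$ be a minimal path, with interior in $X$, from $w$ to a vertex $z$ of $(B\cup P_u\cup P_v)\setminus\{u,v\}$. Now $w$ is not linked to both $u$ and $v$, so we may assume that $z\in V(P_u)$. Then $w$ is linked to $v$, and so $u,v,w$ are consecutive on $\Gamma$.

Since $A$ has girth at least five, either $Q$ or the part of $P_u$ between $z,u$ has an internal vertex. By exchanging the roles of $u,w$ if necessary, we may assume that $Q$ does. Delete the edge $uv$ from $\Gamma$, and add $P_u,P_v$ to the two resulting paths. We obtain two disjoint trees, one containing $p$ and the other $q$, each meeting $B$ in one vertex. The interior of $Q$ has a neighbour in each tree, and so again $\kappa(A,p,q)>k$, a contradiction. This proves (1).

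\medskip

By (1) and the inductive hypothesis, the components of $A\setminus V(\Gamma)$ are arboreal. The path $\Gamma\setminus\{p\}$ is a shortest path of $A\setminus\{p\}$, and so is isometric to a subset of the line. By two applications of \ref{peel}, first $A\setminus\{p\}$ and then $A$ are arboreal. (Shortest paths are removed in a similar way in~\cite{AFGN}.) This proves \ref{K2t}.~\bbox

\section{When no cycle has three marked edges}\label{sec:marked}

We need the following, due to Lov\'asz~\cite[Problem 6.67]{lovasz}:

\begin{thm}\label{lovasz}
If three pairwise disjoint edges of a three-connected graph do not belong to a common cycle, then deleting them disconnects the graph.
\end{thm}

The {\em torso} of a tree-decomposition at a node is obtained from the subgraph induced on its bag by making each of its adhesions a clique. We will use that every two-connected graph has a tree-decomposition in which all adhesions have size two, and each torso is three-connected or a triangle. This is a form of Tutte's decomposition; see~\cite[5.1]{rough}. Each torso is then a minor of the graph.

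\begin{thm}\label{marked}
Let $\mac G$ be a minor-closed class that does not contain $K_r$, and whose members with no $K_{r-1}$ minor form an arboreal class. Then there exists $m$ with the following property. Let $J\in\mac G$ be two-connected and weighted, and let some of its edges be marked, such that no cycle has three marked edges. Then the set of ends of marked edges is $m$-arboreal.
\end{thm}
\Proof
We begin with:

\step{1}{In every connected weighted member $G$ of $\mac G$, the set consisting of a vertex $v$ and its neighbours is arboreal.}
Let $X$ be a component of $G\setminus\{v\}$, and apply \ref{spr} to $X$ and the set of neighbours of $v$ in $X$, giving $M$. The graph obtained from $M$ by adding a vertex adjacent to all others is a minor of $G$. So $M\in\mac G$ has no $K_{r-1}$ minor, and is therefore arboreal. Now (1) follows from \ref{peel} with $Z=\{v\}$.

\medskip

We may assume that there are at least two marked edges; let $e_0$ be one of them. Take a tree-decomposition of $J$ as above, rooted at a node whose bag contains both ends of $e_0$. For the root $t$, let $\alpha_t$ be the set of ends of $e_0$, and for every other node $t$, let $\alpha_t$ be the adhesion between $t$ and its parent.

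Let $I_t$ be the union of the bags of $t$ and its descendants, with $\alpha_t$ removed. Let $A_t$ be the subgraph formed by the edges with an end in $I_t$. A {\em $t$-path} is a path of $A_t$ joining the two vertices of $\alpha_t$, and $\ell_t$ is the length of the shortest $t$-path. Say $t$ is {\em active} if $A_t$ has a marked edge. The active nodes form a subtree containing the root.

\step{2}{If $t$ is active, then some $t$-path has a marked edge, and no $t$-path has two.}
Take a cycle through $e_0$ and a marked edge of $A_t$. It consists of a $t$-path and a path disjoint from $I_t$ that contains $e_0$. The latter makes a cycle with every $t$-path. This proves (2).

\medskip

Let $t$ be active. An edge of the torso at $t$ is {\em important} if it is marked, or joins the two vertices of $\alpha_{t'}$ for an active child $t'$ of $t$. Let $R_t$ consist of $\alpha_t$ and the ends of the important edges. Every end of a marked edge belongs to some $R_t$.

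\step{3}{For each active $t$, the set $R_t$ is arboreal, for every choice of edge-lengths in $J$.}
Let $\tau$ be the torso at $t$. We may assume that $\tau$ is three-connected. Let $e$ be its edge with ends $\alpha_t$, and suppose that there are important edges $e_1,e_2,e_3$ such that $e,e_1,e_2,e_3$ are pairwise disjoint. A cycle of $\tau$ through $e,e_1,e_2$ would yield a $t$-path with two marked edges, by (2) applied to the children of $t$. So there is no such cycle, and by \ref{lovasz}, $\{e,e_1,e_2\}$ is an edge-cut of $\tau$. So is $\{e,e_1,e_3\}$, and hence so is their symmetric difference $\{e_2,e_3\}$, which is impossible.

Thus some set of at most six vertices includes $\alpha_t$ and meets every important edge. Each vertex of $R_t$ is equal or adjacent in $\tau$ to one of them. If each edge $uv$ of $\tau$ is given length $d_J(u,v)$, then $d_\tau$ agrees with $d_J$; and $\tau\in\mac G$. So (3) follows from (1) and the first statement of \ref{peel}.

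\medskip

Next we choose some active nodes to be {\em stops}. The root is a stop of generation zero. Suppose that $t$ is a stop of generation $i$. Say a descendant $t'$ of $t$ is {\em near} $t$ if $A_t$ contains two disjoint paths from $\alpha_t$ to $\alpha_{t'}$ with total length less than $\ell_t/4$. Thus $t$ is near itself. Let $S_t$ be the maximal subtree with root $t$ consisting of active nodes near $t$. The active nodes outside $S_t$ with parent in $S_t$ are the {\em successors} of $t$; they are not near $t$, and we make them stops of generation $i+1$. Let $Y_t$ be the union of the sets $R_{t'}$ for $t'\in V(S_t)$.

\step{4}{For each stop $t$, the set $Y_t$ is arboreal.}
Let $x\in Y_t\setminus\alpha_t$ and $\delta=d_J(x,\alpha_t)$, and let $D$ be the subgraph of $J$ induced on $B(x,\delta/3)$. It is connected, and its vertices belong to $I_t$.

Suppose that $D$ contains both vertices of $\alpha_{t'}$, for some $t'\in V(S_t)$. They are at distance at least $2\delta/3$ from $\alpha_t$, and $t'$ is near $t$, so $2\delta/3<\ell_t/4$. But they are joined in $D$ by a path of length at most $2\delta/3$. With the two paths from $\alpha_t$ to $\alpha_{t'}$, this shows that $\ell_t<\ell_t/2$, a contradiction.

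Consequently $D$ has a tree-decomposition indexed by $S_t$, in which every adhesion is a subset of $Y_t$ of size at most one: restrict the decomposition of $J$ to $D$, and merge each branch hanging off $S_t$ into the node where it hangs. The bag at $t'$ meets $Y_t$ in $R_{t'}\cap V(D)$. This set is arboreal in the metric $d_D$, by (3) with the edges outside $D$ made very long. By \ref{onesum}, $Y_t\cap V(D)$ is arboreal in the metric $d_D$. Since $d_D=d_J$ on $B(x,\delta/6)$, we can apply \ref{scale} to $Y_t$, with $Z=\alpha_t$ and $\rho(y)=d_J(y,\alpha_t)/6$. This proves (4).

\medskip

Now we change the metric, to create slack. Let $J^+$ be obtained from $J$ by multiplying all lengths by $4C$, and then adding, for each stop $t$, a new edge of length $\ell_t$ joining the vertices of $\alpha_t$. (Parallel edges may arise, but only the shortest of each parallel class matters.) Then $d_J\le d_{J^+}\le4Cd_J$. Moreover $J^+$ has no $K_r$ minor, since the new edges are parallel or equal to edges of torsos, no torso has a $K_r$ minor, and $K_r$ is three-connected.

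\step{5}{If $t$ is a stop, every path $P$ of $J^+$ joining the vertices of $\alpha_t$, with nonempty interior in $I_t$, has length at least $C\ell_t$.}
For each successor $t'$ of $t$, let $E_{t'}$ consist of the edges of $A_{t'}$ and the new edges of $t'$ and of the stops below it. If $P$ uses an edge of $E_{t'}$, then its edges in $E_{t'}$ form a subpath joining the vertices of $\alpha_{t'}$. This happens for at most one $t'$. For otherwise, on replacing each such subpath by a $t'$-path with a marked edge, we would obtain a $t$-path with two marked edges, contrary to (2).

If it happens for no $t'$, then $P$ is a $t$-path, with length at least $4C\ell_t$ in $J^+$. If it happens for $t'$, then the remainder of $P$ consists of two disjoint paths of $A_t$ from $\alpha_t$ to $\alpha_{t'}$. Since $t'$ is not near $t$, their total length in $J^+$ is at least $4C\cdot\ell_t/4$. This proves (5).

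\medskip

Let $W_0$ be the set of ends of $e_0$, and let $W_{i+1}$ be the union of $W_i$ and the sets $Y_t$ for the stops $t$ of generation $i$. For such $t$, the set $W_i$ includes $\alpha_t$ and is disjoint from $I_t$. So each component of $J^+\setminus W_i$ that meets $W_{i+1}$ lies in $I_t$ for one such $t$, and has all its neighbours in $\alpha_t$. It is slack by (5), since the vertices of $\alpha_t$ are at distance at most $\ell_t$ in $J^+$. Its intersection with $W_{i+1}$ is a subset of $Y_t$, and so is arboreal by (4). By \ref{slack}, the union of the sets $W_i$ is arboreal. It contains the ends of all marked edges, and this proves \ref{marked}.~\bbox

\section{Scores}\label{sec:scores}

We recall the graphs $\SP_d$ from~\cite{rough}. Each has two roots, and $\SP_1$ is a single edge. If $d$ is odd, $\SP_{d+1}$ is made from two copies of $\SP_d$ joined in series; if $d$ is even, it is made from two copies joined in parallel. Every series-parallel graph is a minor of some $\SP_d$.

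For distinct $p,q\in V(G)$, we say $(G,p,q)$ {\em contains} $\SP_d$ if $G$ has an $\SP_d$ minor in which $p,q$ belong to the branch sets of the two roots, one to each. The order of $p,q$ is immaterial, and containing $\SP_{d+1}$ implies containing $\SP_d$.

The {\em score} of a two-connected graph $G$ is the largest $d$ such that $(G,p,q)$ contains $\SP_d$ for {\em all} distinct $p,q$. We ask for all pairs because we will have no control over the way a subgraph is attached to the rest of the graph.

Let $G$ have score $d$. A subgraph is {\em heavy} if it is two-connected and has score at least $d$. A {\em necklace} consists of three disjoint heavy subgraphs and three disjoint paths, one joining each two of the subgraphs, with interiors disjoint from all three subgraphs.

\begin{thm}\label{doubling}
Let $G$ be two-connected, with score $d$.
\begin{itemize}
\item If $d$ is odd, then $G$ contains no necklace.
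\item If $d$ is even, then there do not exist disjoint connected sets of vertices $U,V,W_1,\ldots,W_{10}$ such that each $W_i$ includes the vertex set of a heavy subgraph, and has neighbours in both $U$ and $V$.
\end{itemize}
\end{thm}
\Proof
Choose $p,q$ such that $(G,p,q)$ does not contain $\SP_{d+1}$. If $\Theta$ is a subgraph with at least two vertices, there are two disjoint minimal paths from $\{p,q\}$ to $\Theta$, ending at $x,y$ say. Then $(\Theta,x,y)$ does not contain $\SP_{d+1}$.

Suppose first that $d$ is odd and $\Theta$ is a necklace. Each of its heavy subgraphs has two {\em ends}, where the paths attach, and we call its other vertices {\em inner}. We find two heavy subgraphs in series between $x$ and $y$, which is a contradiction.
\begin{itemize}
\item If $x,y$ are inner in different heavy subgraphs, use those two.
\item If they are inner in the same one, join them within it to its two ends by disjoint paths, and use the other two.
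\item If $x$ is inner in $B$, and $y$ is on the path joining the other two, use $B$ and one of the others.
\item If $x$ is inner in $B$, and $y$ is on a path with an end $u$ in $B$, join $x$ to the other end of $B$ within $B\setminus\{u\}$, and use the other two.
\item If neither is inner, one of the two ways around the necklace passes through two heavy subgraphs.
\end{itemize}

Now suppose that $d$ is even, and $U,V,W_1,\ldots,W_{10}$ exist. Let $B_i$ be a heavy subgraph in $W_i$.

\step{1}{There are four of the $B_i$, and two disjoint trees, such that each tree meets each of the four in exactly one vertex, and these vertices are its leaves.}
For $i=1,\ldots,10$ in turn, proceed as follows. Let $Y$ be the union of $V$ and the sets $W_j$ with $j\ne i$. We claim that there are two disjoint paths from $B_i$, one to $U$ and one to $Y$, with interiors disjoint from $V(B_i)\cup U\cup Y$. Identify each of $U,Y$ to a vertex, and apply Menger's theorem. Neither of the two new vertices separates $B_i$ from the other, because $W_i$ is connected and has neighbours in $U$ and in $V$. No other vertex separates $B_i$ from both, because $G$ is two-connected. So the paths exist. Add their interiors to $W_i$, and if the second path ends in $W_j$, say that $i$ {\em points} to $j$.

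Each index points to at most one other, so the graph of this relation is three-colourable. Hence there is a set $I$ of four indices, none pointing to another. Let $V'$ be the union of $V$ and the sets $W_j$ with $j\notin I$; it is connected. For $i\in I$, the two paths join $B_i$ to $U$ and to $V'$ through $W_i$. Add these paths to $G[U]$ and $G[V']$ respectively, and take minimal trees containing their ends in the $B_i$. This proves (1).

\medskip

Let $\Theta$ be the union of the two trees and the four heavy subgraphs. Call a vertex of $\Theta$ {\em inner} if it is in neither tree. We claim that there are disjoint connected subgraphs of $\Theta$, containing $x$ and $y$ respectively, such that at least two of the $B_i$ meet each of them in exactly one vertex. This gives two copies of $\SP_d$ in parallel, a contradiction.

If $x,y$ are inner in the same $B_i$, join them to the two trees by disjoint paths of $B_i$. Otherwise, an inner vertex of $B_i$ can be joined within $B_i$ to either tree while avoiding the other. So unless $x,y$ lie in the same tree, we can attach them to different trees, using up at most two of the $B_i$.

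Finally, if $x,y$ lie in the same tree, delete an edge of that tree between them. One of the two parts meets at least two of the $B_i$. The other meets at least one, and we join it to the second tree through that one. This proves the claim, and so proves \ref{doubling}.~\bbox

\section{The proof of \ref{main}}\label{sec:proof}

We restate \ref{main}:

\begin{thm}\label{mainagain}
For every series-parallel graph $H$, the class of graphs with no $H$ minor is arboreal.
\end{thm}
\Proof
We may assume that $H=\SP_k$. Let $\mac G_r$ be the class of graphs with no $H$ minor and no $K_r$ minor. It suffices to show that each $\mac G_r$ is arboreal, and we use induction on $r$. The members of $\mac G_3$ are forests, so let $r\ge4$ and assume that $\mac G_{r-1}$ is arboreal.

Let $\mac G_{r,d}$ be the class of members of $\mac G_r$ in which every two-connected block has score less than $d$. Thus $\mac G_{r,1}$ consists of forests, and $\mac G_{r,k}=\mac G_r$. We use a second induction, on $d$, and assume that $\mac G_{r,d}$ is arboreal. By \ref{onesum}, it remains to show that a two-connected weighted graph $G\in\mac G_r$ with score exactly $d$ is arboreal.

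For $x\in V(G)$, let $\rho(x)$ be the least $R$ such that $B(x,R)$ includes the vertex set of a heavy subgraph. This exists because $G$ is heavy, and $\rho$ is positive and $1$-Lipschitz. (The plateau at $x$ consists of the scales from $\rho(x)$ upwards.)

\step{1}{Each ball $B(x,\rho(x)/3)$ is arboreal.}
The subgraph induced on $B(x,2\rho(x)/3)$ is connected and has no heavy subgraph, so it belongs to $\mac G_{r,d}$. It contains all shortest paths between points of $B(x,\rho(x)/3)$. This proves (1).

\medskip

Examine the vertices in order of increasing $\rho$, and put $x$ in a set $Z$ if its distance from each vertex already in $Z$ is more than $4\rho(x)$. Then $d_G(x,Z)\le4\rho(x)$ for all $x$. By (1) and \ref{scale}, it is enough to prove that $Z$ is arboreal.

For $z\in Z$, let $D_z=B(z,\rho(z))$. This set is connected, and includes the vertex set of a heavy subgraph $B_z$. For distinct $z,w\in Z$ we have $d_G(z,w)>2(\rho(z)+\rho(w))$, and so $D_z,D_w$ are at distance at least $d_G(z,w)/2$. Let $G'$ be obtained by contracting each $D_z$ to a vertex, which we also call $z$, keeping the shortest of any parallel edges. By cutting a shortest path of $G'$ at its vertices in $Z$, we see that $d_G/2\le d_{G'}\le d_G$ on $Z$. So we may work with $d_{G'}$.

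\step{2}{If $d$ is even, then $Z$ is arboreal.}
Apply \ref{spr} to $G'$ and $Z$, giving $M$. Each vertex of $M$ corresponds to a connected subgraph of $G$ that contains some $B_z$. By \ref{doubling}, $M$ has no $K_{2,10}$ minor, and so it is arboreal by \ref{K2t}. This proves (2).

\step{3}{If $d$ is odd, then $Z$ is arboreal.}
Since $G$ is two-connected, all cutvertices of $G'$ belong to $Z$. By \ref{onesum}, it suffices to show that $Z\cap V(A)$ is arboreal for each two-connected block $A$ of $G'$.

For $z\in Z\cap V(A)$, let $D_z^*$ be the set of vertices of $G$ corresponding to the component of $G'\setminus E(A)$ that contains $z$. These sets are disjoint and connected, and together with $V(A)\setminus Z$ they cover $V(G)$. There are two disjoint paths from $B_z$ to $V(G)\setminus D_z^*$. Consequently $D_z^*$ can be partitioned into two connected sets, each meeting $B_z$ and each with a neighbour outside $D_z^*$. Contract them to vertices $z',z''$; these are adjacent, and we mark the edge $z'z''$. Doing this for every $z$, and keeping the shortest of any parallel edges, gives a minor $J$ of $G$.

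The graph $J$ is two-connected. Indeed, $A$ is obtained from it by contracting the marked edges, so deleting a vertex of $V(A)\setminus Z$ leaves it connected. So does deleting both $z'$ and $z''$, and each of these two has a neighbour in what remains.

Give each marked edge the length of the shortest edge of $A$. Then
$$d_A(z,w)\le d_J(z',w')\le3d_A(z,w)\qquad\text{for all }z,w\in Z\cap V(A).$$

Suppose that some cycle of $J$ has three marked edges, and let $z'z''$ be one of them. Continue the two adjacent edges of the cycle, within the two parts of $D_z^*$, until they first reach $B_z$. They reach it at distinct vertices. Doing this for all three edges, and routing the rest of the cycle through the corresponding contracted sets, gives a necklace in $G$, contrary to \ref{doubling}.

So no cycle of $J$ has three marked edges. By \ref{marked} with $\mac G=\mac G_r$, the ends of the marked edges form an arboreal set. This proves (3).

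\medskip

From (2) and (3), $G$ is arboreal. This completes both inductions, and proves \ref{mainagain}.~\bbox

\section{The consequences and the converse}\label{sec:converses}

Matou\v{s}ek~\cite{matousek} proved that for $1<p<\infty$, every weighted tree with $n$ vertices embeds in $\ell_p$ with distortion $O((\log\log n)^{\min(1/2,1/p)})$. We deduce:

\begin{thm}\label{lp}
Let $H$ be series-parallel, and $1<p<\infty$. Every connected weighted $n$-vertex graph with no $H$ minor embeds in $\ell_p$ with distortion $O((\log\log n)^{\min(1/2,1/p)})$, where the constant depends only on $H$ and $p$.
\end{thm}
\Proof
Take maps $f_1,\ldots,f_m$ as in \ref{main}. The image of each has at most $n$ points, and so lies isometrically in a weighted tree with at most $2n$ vertices. Embed each of these trees by Matou\v{s}ek's theorem, and take the direct sum of the $m$ resulting maps. This proves \ref{lp}.~\bbox

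\noindent{\bf Proof of \ref{classify}.\ \ }
The first case is \ref{pw}, and the third is \ref{rao}. In the second, the lower bound follows from \ref{trees}, and the upper bound from \ref{lp} with $p=2$.~\bbox

\noindent{\bf Proof of \ref{equiv}.\ \ }
The first statement implies the second, by \ref{main}. Lee, de Mesmay and Moharrami~\cite{LdMM} proved that every weighted $n$-vertex tree embeds in $\ell_1^{O(\log n)}$ with bounded distortion. So the second implies the third, as in the proof of \ref{lp}.

Finally, the diamond graphs are series-parallel. By a theorem of Brinkman and Charikar~\cite{BC} (see also~\cite{LN}), embedding an $n$-vertex diamond graph in $\ell_1$ with distortion $D$ requires dimension $n^{\Omega(1/D^2)}$. So the third statement implies the first.~\bbox

In particular, if $H$ is not series-parallel then \ref{main} fails for $H$, because no series-parallel graph has an $H$ minor. That the series-parallel graphs are not arboreal is not new: it follows from \ref{rao} and \ref{trees}, and see also Lee, Naor and Peres~\cite{LNP}.

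\section*{AI use}
The results in this paper were found and written up by an AI system.

\end{document}
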